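\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\tcn}{tcn}
\DeclareMathOperator{\ctd}{\overline{td}}
\newcommand{\cchi}{\chi_{\star}}
\newcommand{\dchi}{\chi_{\Delta}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Cl}[1]{C\langle #1\rangle}
\newcommand{\Fl}[1]{F\langle #1\rangle}

\title{A Tight Treedepth Bound for Clustered Colouring\\ of Minor-Closed Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
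Norin, Scott, Seymour and Wood conjectured that the graphs excluding a fixed minor of connected treedepth $h$ are $(2h-2)$-colourable with monochromatic components of bounded size. We prove this conjecture. The bound is attained for every $h$, and the best previous bound was $3h-3$. The conjecture follows from a stronger result: these graphs are $(h-1)$-colourable with monochromatic components of bounded degree and bounded treewidth.
\end{abstract}

\section{Introduction}

We consider vertex colourings of finite simple graphs in which adjacent vertices may share a colour. A \emph{monochromatic component} is a component of the subgraph induced by a colour class. If all monochromatic components have maximum degree at most $d$, then the colouring has \emph{defect} $d$. If they all have at most $c$ vertices, then it has \emph{clustering} $c$. For a graph class $\GG$, the \emph{defective chromatic number} $\dchi(\GG)$ is the least number of colours with which the graphs in $\GG$ can be coloured with bounded defect. The \emph{clustered chromatic number} $\cchi(\GG)$ is the corresponding number for bounded clustering. Wood~\cite{WoodSurvey} surveys both parameters.

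On minor-closed classes these parameters are governed by one family of graphs. The \emph{closure} of a rooted tree is the graph in which each vertex is joined to all its descendants, and the \emph{depth} of the tree counts the vertices on a longest path starting at the root. Write $\Cl{h,k}$ for the closure of the complete $k$-ary tree of depth $h$. The \emph{connected treedepth} $\ctd(H)$ of a graph $H$ is the least $h$ such that $H$ is a subgraph of $\Cl{h,k}$ for some $k$. One may always take $k=|V(H)|$, and $\ctd$ does not increase when passing to a minor. A minor-closed class $\GG$ is \emph{proper} if it omits some graph. Its \emph{tree-closure-number} is then
\[
\tcn(\GG):=\min\{h:\Cl{h,k}\notin\GG\text{ for some }k\}.
\]
Colouring $\Cl{h,k}$ with defect less than $k$ requires $h$ colours, so $\cchi(\GG)\geq\dchi(\GG)\geq\tcn(\GG)-1$.

Norin, Scott and Wood~\cite{NSW} proved that equality holds throughout when $\GG$ has bounded treedepth, and that $\cchi(\GG)\leq 2\tcn(\GG)-2$ when $\GG$ has bounded pathwidth. Our main result is that the second bound needs no width assumption.

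\begin{thm}\label{Main}
For every proper minor-closed class $\GG$,
\[
\cchi(\GG)\leq 2\tcn(\GG)-2.
\]
\end{thm}

We derive Theorem~\ref{Main} from the following result, which uses the least possible number of colours for every class.

\begin{thm}\label{Structure}
For every proper minor-closed class $\GG$ there exist $d,w\in\N$ such that every graph in $\GG$ has a $(\tcn(\GG)-1)$-colouring in which each monochromatic component has maximum degree at most $d$ and treewidth at most $w$.
\end{thm}

Both theorems are proved in Section~\ref{Treewidth}. We first compare them with earlier work. Let $\MM_H$ denote the class of graphs with no $H$ minor. Ossona de Mendez, Oum and Wood~\cite{OOW} conjectured that $\dchi(\MM_H)=\ctd(H)-1$. For clustered colouring, Norin, Scott, Seymour and Wood~\cite{NSSW} proved the bound $\cchi(\MM_H)\leq 2^{\ctd(H)+1}-4$ and proposed the following.

\begin{conj}[\cite{NSSW}]\label{Conj}
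$\cchi(\MM_H)\leq 2\ctd(H)-2$ for every graph $H$.
\end{conj}

The conjecture on defective colouring was settled by Liu~\cite{Liu}. His result says that $\dchi(\GG)=\tcn(\GG)-1$ for every proper minor-closed class $\GG$, and we use it in the following form.

\begin{thm}[\cite{Liu}]\label{Liu}
For all $h\geq2$ and $k\geq1$ there exists $d$ such that every graph with no $\Cl{h,k}$ minor is $(h-1)$-colourable with defect $d$.
\end{thm}

Liu and Oum~\cite{LO} showed that graphs of bounded degree excluding a fixed minor are 3-colourable with bounded clustering. From this Liu deduced that $\cchi(\MM_H)\leq 3\ctd(H)-3$, which to our knowledge was the best general bound before the present paper. Three colours are needed in the theorem of Liu and Oum, but two suffice when the treewidth is bounded.

\begin{thm}[Alon, Ding, Oporowski and Vertigan~\cite{ADOV}]\label{ADOV}
For all $d,w\in\N$ there exists $c$ such that every graph with maximum degree at most $d$ and treewidth at most $w$ is 2-colourable with clustering $c$.
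\end{thm}

Liu thereby obtained Theorem~\ref{Main} for classes of bounded treewidth, and hence Conjecture~\ref{Conj} for planar $H$. The conjecture was also known for some special non-planar graphs. For example, Dujmovi\'c, Esperet, Morin and Wood~\cite{DEMW} proved that $\cchi(\MM_{K_t})=t-1$. As for Theorem~\ref{Structure}, the same conclusion with twice as many colours follows from Theorem~\ref{Liu} and the result of DeVos et al.~\cite{DeVos} that graphs excluding a fixed minor can be partitioned into two induced subgraphs of bounded treewidth.

Since $\tcn(\MM_H)\leq\ctd(H)$, Theorem~\ref{Main} proves Conjecture~\ref{Conj} in full. It is shown in~\cite{NSSW} that $\cchi(\MM_{\Cl{h,3}})\geq 2h-2$. So Theorem~\ref{Main} is tight, and we obtain the following exact values, which are new for $h\geq4$.

\begin{cor}
$\cchi(\MM_{\Cl{h,k}})=2h-2$ for all $h\geq2$ and $k\geq3$.
\end{cor}

Here is the idea behind Theorem~\ref{Structure}. Start with a colouring of bounded defect. If a monochromatic component has large treewidth, then it contains a large flat wall. This wall encloses many regions whose neighbours all have the same colour, apart from a bounded set of apex vertices. We try to recolour one such region by induction. If every region resists, then we find a set $E$ of differently coloured apex vertices, and many tree-closure minors attached to $E$ in a part of the graph that can be bypassed. It follows that we could have attached a gadget forcing a repeated colour on $E$ without creating a forbidden minor. Attaching a maximal collection of gadgets at the outset rules this out.

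The bypassing argument is the irrelevant vertex technique of Robertson and Seymour~\cite{RS13,RS22}. The gadgets come from the standard lower bound constructions (see~\cite{NSSW,WoodSurvey}). The idea of limiting the number of colours on a set to which tree-closure minors are attached appears in Liu's proof of Theorem~\ref{Liu}, in the form of labelled hyperedges.

\section{Walls}\label{Walls}

This section contains all the topology in the proof. Its main result is Lemma~\ref{Flowers}.

Write $[i,j]$ for $\{i,i+1,\dots,j\}$. A non-empty set of vertices is \emph{connected} if it induces a connected subgraph, and we identify components with their vertex sets. A \emph{model} of a graph $F$ in a graph $G$ is a family $(M_x:x\in V(F))$ of disjoint connected sets in $G$, called \emph{branch sets}, such that $M_x$ and $M_y$ are joined by an edge whenever $xy\in E(F)$. Thus $F$ is a minor of $G$ exactly when it has a model in $G$. A \emph{linkage} is a set of disjoint paths, where one-vertex paths are allowed. The ends of the paths are its \emph{terminals}. Two linkages are \emph{equivalent} if their paths join the same pairs of terminals.

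For $r\geq3$, take the grid with $r$ rows of $2r$ vertices. Between rows $j$ and $j+1$, delete the $i$-th vertical edge whenever $i\equiv j\pmod 2$, and then delete the two vertices of degree~1. An \emph{$r$-wall} is a subdivision of the resulting graph. Its \emph{pegs} are the vertices that had degree 2 before subdividing. An $r$-wall has $r$ disjoint horizontal paths, each containing a peg, and $r$ disjoint vertical paths, each meeting every horizontal path.

\begin{thm}[Grid Minor Theorem~\cite{RS5}]\label{Grid}
For every $r\geq3$ there exists $g(r)$ such that every graph with treewidth at least $g(r)$ has an $r$-wall as a subgraph.
\end{thm}

A \emph{separation} of $G$ is a pair $(V_1,V_2)$ of sets with union $V(G)$ such that no edge joins $V_1\setminus V_2$ to $V_2\setminus V_1$. A \emph{reduction} takes a separation with $|V_1\cap V_2|\leq3$, deletes $V_2\setminus V_1$, and makes $V_1\cap V_2$ a clique. We use the Flat Wall Theorem of Robertson and Seymour~\cite{RS13} in the version of Kawarabayashi, Thomas and Wollan~\cite{KTW}, omitting the conclusions that we do not need.

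\begin{thm}[Flat Wall Theorem~\cite{KTW}]\label{Flat}
For every $t$ there exists $a(t)$ such that for every $r\geq3$ there exists $r'$ with the following property. If $W$ is an $r'$-wall in a $K_t$-minor-free graph $G$, then there is a set $A$ of at most $a(t)$ vertices, an $r$-wall $W'\subseteq W-A$, and a separation $(U,B)$ of $G-A$ such that:
\begin{itemize}
\item $V(W')\subseteq B$, and the pegs of $W'$ (suitably chosen) lie in $U\cap B$; and
\item some sequence of reductions, deleting no vertex of $U\cap B$, turns $G[B]$ into a graph that can be drawn without crossings in a closed disc with $U\cap B$ on the boundary.
\end{itemize}
\end{thm}

\begin{thm}[Robertson and Seymour~\cite{RS22}]\label{Linkage}
For every $p$ there exists $\lambda$ with the following property. Let $G=\Gamma\cup K$, where $\Gamma$ is drawn without crossings in the sphere. Let $\Delta_1\supset\dots\supset\Delta_\lambda$ be closed discs bounded by disjoint cycles of $\Gamma$, such that $\Delta_1$ contains no vertex of $K$. Let $v$ be a vertex of $\Gamma$ in the interior of $\Delta_\lambda$. Then every linkage in $G$ with at most $p$ terminals, all in $K$, is equivalent to a linkage in $G-v$.
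\end{thm}

Given sets $A,Y\subseteq V(G)$, an \emph{$m$-flower} consists of a connected set $P\subseteq Y\setminus A$, called its \emph{centre}, and $m$ distinct components of $G-A-P$ that meet $Y$, called its \emph{petals}. Its vertices are those of the centre and the petals. In our application $Y$ is a monochromatic component, and the petals are the regions that we try to recolour.

\begin{lem}\label{Flowers}
For all $t,m,p\in\N$ there exists $w$ with the following property. Let $G$ be a $K_t$-minor-free graph, and let $Y\subseteq V(G)$ induce a subgraph with treewidth greater than $w$. Then there is a set $A$ of at most $a(t)$ vertices such that, for every set $T$ of at most $p$ vertices, there are $m$ pairwise disjoint $m$-flowers whose union $Z$ satisfies:
\begin{enumerate}
\item[\rm(a)] $Z\cap(A\cup T)=\emptyset$; and
\item[\rm(b)] every linkage in $G-A$ with all its terminals in $T$ is equivalent to a linkage in $G-A-Z$.
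\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda$ be given by Theorem~\ref{Linkage}. A \emph{nest} in a graph $J$ drawn in the sphere consists of:
\begin{itemize}
\item closed discs $\Delta_0\supset\Delta_1\supset\dots\supset\Delta_{\lambda+1}$ bounded by disjoint cycles of $J$;
\item disjoint closed discs $\Omega_1,\dots,\Omega_m$ in the interior of $\Delta_{\lambda+1}$; and
\item for each $i\in[1,m]$, a connected subgraph $J_i$ of $J$ that is drawn in $\Omega_i$, includes the boundary of $\Omega_i$, and has $m$ faces inside $\Omega_i$ that each contain a vertex of $J$.
\end{itemize}
The usual drawing of a large wall contains a nest: take $m$ disjoint subwalls, delete $m$ well-separated interior vertices from each, and surround them all by $\lambda+2$ concentric cycles. A wall is a subdivision of a 3-connected planar graph, so by Whitney's theorem its drawing in the sphere is unique up to homeomorphism. Hence there exists $r_0$ such that every $r_0$-wall drawn in the sphere contains $3p+2$ nests whose discs $\Delta_0$ are pairwise disjoint. Let $r:=g(r_0)+1$, let $r'$ be given by Theorem~\ref{Flat}, and let $w:=g(r')$.

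By Theorem~\ref{Grid}, $G[Y]$ contains an $r'$-wall. Apply Theorem~\ref{Flat} to obtain $A$, $W'$ and $(U,B)$. Let $\Gamma$ be the reduced graph, drawn in a disc that we regard as part of the sphere, and let $o$ be a point outside this disc.

Call each component of $G[B]-V(\Gamma)$ a \emph{flap}, and call its neighbours in $V(\Gamma)$ its \emph{attachments}. A flap avoids $U$, so it has no other neighbours in $G-A$. The attachments of each flap form a clique in $\Gamma$ of size at most 3. Indeed, this property survives each reduction: a clique lies on one side of the separation, so afterwards each flap is either unchanged or has all its attachments in the new clique. After deleting surplus edges from $\Gamma$, we may assume that $uv\in E(\Gamma)$ if and only if $G[B]$ has a $uv$-path with no internal vertex in $\Gamma$. Let $\Gamma_Y$ be the subgraph of $\Gamma$ on $V(\Gamma)\cap Y$ consisting of the edges for which there is such a path in $G[B\cap Y]$.

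A \emph{cross} is the union of a horizontal path and a vertical path of $W'$. Each cross contains a peg, and thus meets $V(\Gamma)$. If a connected set in $G[B\cap Y]$ meets $V(\Gamma)$, then its intersection with $V(\Gamma)$ is connected in $\Gamma_Y$. This applies to each cross and to the union of any two crosses. By the Helly property of subtrees, every tree-decomposition of $\Gamma_Y$ has a bag meeting every cross. Such a bag has at least $r$ vertices. So $\Gamma_Y$ has treewidth at least $g(r_0)$, and therefore contains $3p+2$ nests with disjoint discs $\Delta_0$.

Now let $T$ be given. Choose one of these nests such that $\Delta_0$ avoids $o$, the vertices of $T\cap V(\Gamma)$, and the attachments of all flaps that meet $T$. Since $o\notin\Delta_0$, no vertex of $U$ lies in the interior of $\Delta_0$.

For $i\in[1,m]$, form $P_i$ from $V(J_i)$ by adding, for each edge $uv$ of $J_i$, a $uv$-path in $G[B\cap Y]$ with no internal vertex in $\Gamma$. Then $P_i$ is a connected subset of $Y\setminus A$, and $P_i\cap V(\Gamma)=V(J_i)$. Let $\Theta$ be one of the $m$ specified faces of $J_i$, and let $y$ be a vertex of $\Gamma_Y$ in $\Theta$. Consider the set consisting of the vertices of $\Gamma$ in $\Theta$ and all flaps with an attachment in $\Theta$. This set avoids $U$, and the attachments of a flap are pairwise adjacent in $\Gamma$. So every edge of $G-A$ leaving this set ends in $V(J_i)$. The set therefore includes the component of $G-A-P_i$ that contains $y$. Thus the $m$ faces give $m$ distinct components meeting $Y$, and we have an $m$-flower with centre $P_i$.

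The vertices of $\Gamma$ in this flower lie in $\Omega_i$. A flap that meets the flower has two attachments in $J_i$, or has an attachment in the interior of $\Omega_i$. In either case, more than half of its attachments lie in $\Omega_i$. Hence the $m$ flowers are pairwise disjoint, and their union $Z$ satisfies (a).

It remains to prove (b). Obtain $G^\circ$ from $G-A$ by deleting each flap with an attachment in $\Delta_0$, and making its attachments a clique. Then $G^\circ=\Gamma^\circ\cup K$, where $\Gamma^\circ$ is the part of $\Gamma$ drawn in $\Delta_0$, and $K$ is obtained from $G^\circ$ by deleting the vertices in the interior of $\Delta_0$. Let $L$ be a linkage in $G-A$ with terminals in $T$. These terminals lie in $K$. Replacing each passage through a deleted flap by an edge gives an equivalent linkage in $G^\circ$. Apply Theorem~\ref{Linkage} to delete the vertices in $\Delta_{\lambda+1}$ one at a time, noting that the cycles bounding $\Delta_1,\dots,\Delta_\lambda$ remain intact. We obtain an equivalent linkage $L^\circ$ in $G^\circ$ with no vertex in $\Delta_{\lambda+1}$. We may assume that its paths are induced in $G^\circ$.

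Replace each edge of $L^\circ$ that is not in $G$ by a path through a deleted flap attached to both its ends. No flap is used twice, since disjoint induced paths use at most one edge of a clique of size at most 3. Each flap used has an attachment outside $\Delta_{\lambda+1}$. So it has none in the interior of $\Delta_{\lambda+1}$, and it avoids $Z$. The result is a linkage in $G-A-Z$ equivalent to $L$.
\end{proof}

The next routine lemma allows us to reroute models as well as linkages.

\begin{lem}\label{Skeleton}
Let $F$ be a graph with at most $f$ vertices, none of them isolated. Let $(M_x)$ be a model of $F$ in a graph $J$, and let $N\subseteq V(J)$. Then $J$ has a linkage $L$ with at most $6(f^2+|N|)$ terminals such that:
\begin{itemize}
\item each vertex of $N$ is a one-vertex path of $L$; and
\item for every linkage $L'$ in $J$ equivalent to $L$, there is a model $(M'_x)$ of $F$ in $J[V(L')]$ with $M'_x\cap N=M_x\cap N$ for all $x\in V(F)$.
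\end{itemize}
\end{lem}

\begin{proof}
For each edge $xy$ of $F$, choose an edge between $M_x$ and $M_y$ and mark its ends. Also mark the vertices of $N$. At most $\mu:=f^2+|N|$ vertices are marked. In each $J[M_x]$ take a minimal tree containing the marked vertices of $M_x$, and let $\Phi$ be the union of these trees. All leaves of $\Phi$ are marked, so at most $\mu$ vertices have degree at least 3 in $\Phi$. Mark these too. The unmarked vertices of $\Phi$ have degree 2, and induce at most $2\mu$ paths in $\Phi$. Let $L$ consist of these paths and of all marked vertices, as one-vertex paths. Then $L$ has at most $6\mu$ terminals. Each chosen edge, and each edge of $\Phi$ not in $L$, joins two terminals. So replacing each path of $L$ in $\Phi$ by its counterpart in $L'$ gives the required model.
\end{proof}

\section{Precolouring}\label{Precolouring}

We now extend Theorem~\ref{Liu} so that a few vertices may be precoloured, and specified sets may be required to repeat a colour. For this section and the next, fix integers $k\geq h\geq2$. All colourings use the colours $[1,h-1]$. A set of vertices is \emph{rainbow} if its members have distinct colours.

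For $s\in[0,h-1]$ and $\ell\in\N$, let $\Fl{s,\ell}$ consist of a copy of $\Cl{h-s,\ell}$, called the \emph{body}, and $s$ pairwise non-adjacent vertices complete to the body, called \emph{hubs}. For a set $S$ of $s$ vertices in a graph, an \emph{$(S,\ell)$-model} is a model of $\Fl{s,\ell}$ in which the branch set of each hub contains a vertex of $S$. We call its branch sets \emph{hub sets} and \emph{body sets}. Each hub set contains exactly one vertex of $S$, and the body sets avoid $S$.

Define
\[
k_0:=k,\qquad k_{s+1}:=|V(\Fl{s,k_s})|\ \text{ for }s\in[0,h-2],\qquad f:=k_{h-1}.
\]
Then $k_0<\dots<k_{h-1}$, and each graph $\Fl{s,k_s}$ has at most $f$ vertices (the last one has $h$). A graph with no $\Cl{h,k}$ minor has no $K_{k_1}$ minor. Let $a:=a(k_1)$, as in Theorem~\ref{Flat}.

An \emph{instance} is a tuple $\II=(G,\EE,R,\rho)$, where:
\begin{itemize}
\item $G$ is a graph;
\item $\EE$ is a set of non-empty subsets of $V(G)$, each of size at most $h-1$; and
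\item $R$ is a set of at most $a+1$ vertices of $G$, and $\rho$ is a colouring of $R$.
\end{itemize}
To \emph{attach an $n$-gadget} at a set $E$ is to add $n$ disjoint copies of $\Cl{h-|E|,n}$, all complete to $E$. Let $\II^n$ be the graph obtained from $G$ by attaching an $n$-gadget at each $E\in\EE$.

Given $R$ and $\rho$, an \emph{obstruction} in a graph $J$ with $R\subseteq V(J)$ is one of the following:
\begin{enumerate}
\item[(O1)] a model of $\Cl{h,k}=\Fl{0,k_0}$ in $J$;
\item[(O2)] an $(S,k_{|S|})$-model in $J-(R\setminus S)$, for some non-empty rainbow set $S\subseteq R$.
\end{enumerate}
Whether a model of $\Fl{s,k_s}$ is an obstruction depends only on the intersections of its branch sets with $R$. The instance $\II$ is \emph{admissible} if no graph $\II^n$ contains an obstruction. A \emph{$d$-solution} of $\II$ is a colouring of $G$ extending $\rho$ such that:
\begin{enumerate}
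\item[(S1)] no edge between $R$ and $V(G)\setminus R$ is monochromatic;
\item[(S2)] the colouring of $G-R$ has defect $d$; and
\item[(S3)] no set in $\EE$ is rainbow.
\end{enumerate}

We need the following pigeonhole lemma. Its proof sacrifices one subtree to the root, as in the treatment of weak closures in~\cite{NSSW}.

\begin{lem}\label{Pigeonhole}
Suppose that each branch set in a model of $\Cl{j,2c\ell}$ has one of $c$ labels. Then for some label $\alpha$ there is a model of $\Cl{j,\ell}$ in which each branch set is a union of original branch sets, at least one of which has label $\alpha$.
\end{lem}

\begin{proof}
This is trivial for $j=1$. For $j\geq2$, apply induction below each of the $2c\ell$ children of the root. Some $\ell+1$ of the resulting models have the same label $\alpha$. Merge one of them into the branch set of the root, and keep the other $\ell$.
\end{proof}

\begin{lem}\label{Solution}
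There exists $d=d(h,k)$ such that every admissible instance has a $d$-solution.
\end{lem}

\begin{proof}
Let $\ell_{h-1}:=2(a+1)^hf$, and let $\ell_{j-1}:=4\ell_j$ for $j\in[1,h-1]$. Let $d$ be given by Theorem~\ref{Liu} for $\Cl{h,\ell_0}$, and let $n:=hd+1$.

Let $\II=(G,\EE,R,\rho)$ be admissible. We build graphs $B_{h-1},\dots,B_0$. To form $B_{h-1}$, take $n$ disjoint copies of $\II^n-R$ and a clique of new vertices $u_1,\dots,u_{h-1}$. Join $u_i$ to every copy of every vertex that has a neighbour in $\rho^{-1}(i)$ in $\II^n$. Write $U_j:=\{u_1,\dots,u_j\}$, so that $U_0=\emptyset$. For $j=h-1,\dots,1$, form $B_{j-1}$ from $n$ copies of $B_j$ by identifying their copies of $u_i$ for each $i\leq j-1$.

\begin{claim}\label{NoModel}
For all $j\in[0,h-1]$ and $S\subseteq U_j$, the graph $B_j-(U_j\setminus S)$ has no $(S,\ell_j)$-model.
\end{claim}

\begin{proof}
In any graph $J$, the body sets of an $(S,\ell)$-model lie in a single component $D$ of $J-S$. Intersecting the hub sets with $D\cup S$ gives an $(S,\ell)$-model in $J[D\cup S]$. We use this observation in a downward induction on $j$.

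Suppose that the claim fails for $j=h-1$. We may assume that the model uses only $S$ and one copy of $\II^n-R$. Let $u_i\in S$, and let $M_i$ be its hub set. Assign each component of $M_i\setminus\{u_i\}$ to a vertex of $\rho^{-1}(i)$ adjacent to it in $\II^n$. For $v\in\rho^{-1}(i)$, let $M_v$ consist of $v$ and the components assigned to $v$. The sets $M_v$ are disjoint and connected in $\II^n$. For each $u_i\in S$, every body set is adjacent to $M_v$ for some $v\in\rho^{-1}(i)$. Label each body set by a choice of one such vertex $v$ for each $u_i\in S$. There are at most $(a+1)^h$ labels. By Lemma~\ref{Pigeonhole}, $\II^n-(R\setminus S')$ has an $(S',f)$-model for some rainbow set $S'\subseteq R$ of size $|S|$. As $f\geq k_{|S|}$, this gives an obstruction in $\II^n$, a contradiction.

Now assume the claim for some $j\geq1$. Suppose that $B_{j-1}-(U_{j-1}\setminus S)$ has an $(S,4\ell_j)$-model, where $S\subseteq U_{j-1}$. We may assume that it lies in one copy of $B_j$. The body has depth at least 2, since $|S|\leq h-2$. We distinguish three cases according to the position of $u_j$ in this copy.

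If $u_j$ is unused, or lies in a body set other than that of the root, then discarding branch sets leaves an $(S,\ell_j)$-model avoiding $u_j$.

If $u_j$ lies in the body set of the root, then regard this set as a further hub set, and take a new body from the subtree at one child of the root. This gives an $(S\cup\{u_j\},\ell_j)$-model.

If $u_j$ lies in the hub set containing $u_i$, then partition this set into two connected sets, one containing $u_i$ and the other containing $u_j$. Label each body set by a part to which it is adjacent. Lemma~\ref{Pigeonhole} gives either an $(S,\ell_j)$-model avoiding $u_j$, or an $((S\setminus\{u_i\})\cup\{u_j\},\ell_j)$-model avoiding $u_i$.

Each outcome contradicts the claim for $j$.
\end{proof}

By Claim~\ref{NoModel}, $B_0$ has no $\Cl{h,\ell_0}$ minor. So $B_0$ has an $(h-1)$-colouring with defect $d$. In any copy of $B_j$, fewer than $n$ monochromatic edges are incident with $U_j$. Hence one of the $n$ pieces from which that copy was built has no monochromatic edge between $U_j$ and its vertices outside $U_j$. Choose such a piece successively for $j=0,1,\dots,h-1$. We reach a rainbow copy of $U_{h-1}$ and a copy of $\II^n-R$ attached to it, with no monochromatic edge between them. Rename the colours so that $u_i$ has colour $i$.

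Together with $\rho$, this gives a colouring of $\II^n$ whose restriction to $G$ satisfies (S1) and (S2). Moreover, every vertex of $\II^n$ has at most $d$ neighbours of its own colour outside $R$.

To verify (S3), suppose that a rainbow set of size $s\leq h-1$ is complete to $n$ disjoint copies of $\Cl{h-s,n}$ in $\II^n-R$. Since $sd<n$, the root of some copy extends it to a rainbow set of size $s+1$. If $s+1\leq h-1$, then the new set is complete to $n$ disjoint copies of $\Cl{h-s-1,n}$, and we may repeat the argument. A rainbow member of $\EE$ would therefore extend to a rainbow set of size $h$, which is impossible.
\end{proof}

The next lemma says that, for the purpose of finding obstructions, a bounded number of bounded-size minors can stand in for an arbitrarily large gadget. This is the reason for our choice of $k_0,\dots,k_{h-1}$.

\begin{lem}\label{Substitution}
Let $J$ be a graph, and let $\rho$ be a colouring of a set $R\subseteq V(J)$. Let $E\subseteq V(J)$ have size $s\in[1,h-1]$, and let $Z\subseteq V(J)\setminus(E\cup R)$. Suppose that $J[Z\cup E]$ contains $f+h$ distinct $(E,k_s)$-models that are pairwise disjoint outside $E$. If attaching an $n$-gadget to $J-Z$ at $E$ gives a graph with an obstruction, then $J$ contains an obstruction.
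\end{lem}

\begin{proof}
Obtain $J'$ from $J-Z$ by making $E$ a clique and adding $f$ disjoint copies of $\Cl{h-s,k_s}$ complete to $E$. We first find a model of $J'$ in $J$. For each $v\in E$, merge into $v$ all the hub sets containing $v$, as well as the whole body of one model, using a different model for each $v$. This makes $E$ a clique and leaves at least $f$ bodies. Only vertices of $Z$ have been merged into other vertices, and $Z\cap R=\emptyset$. So it suffices to find an obstruction in $J'$.

Let $Q$ be the vertex set of the gadget. Let $(M_x)$ be the given obstruction, which is a model of $F:=\Fl{s',k_{s'}}$ for some $s'$. Let $I:=\{x\in V(F):M_x\subseteq Q\}$. Hub sets meet $R$, so $I$ contains no hub. If $x\notin I$ and $M_x$ meets $Q$ or has a neighbour in $Q$, then $M_x$ meets $E$.

We show that each component of $F[I]$ is a subgraph of $\Cl{h-s,k_s}$. If $s'<s$, then such a component has at most $k_{s'+1}\leq k_s$ vertices. It also has connected treedepth at most $h-s$, being a minor of $\Cl{h-s,n}$, and the assertion follows. If $s'=s$, then $F[I]$ is a subgraph of the body, which is $\Cl{h-s,k_s}$. If $s'>s$, then $I$ is empty, since otherwise all $s'$ hub sets would meet $E$.

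We can therefore embed $F[I]$ in the $f$ added copies, using single vertices as branch sets. For $x\notin I$, use the branch set $M_x\setminus Q$, which is connected in $J'$ because $E$ is a clique. Consider an edge $xy$ of $F$ with $y\notin I$. If $x\in I$, then $M_y$ meets $E$, and $E$ is complete to the added copies. If $x\notin I$, then either $M_x$ and $M_y$ are joined by an edge of $J-Z$, or both meet the clique $E$. So we have a model of $F$ in $J'$. Its branch sets meet $R$ as before, and thus it is an obstruction.
\end{proof}

\section{Treewidth}\label{Treewidth}

We now bound the treewidth of the monochromatic components without increasing the defect. Let $d$ be as in Lemma~\ref{Solution}.

\begin{lem}\label{Key}
There exists $w=w(h,k)$ such that every admissible instance $(G,\EE,R,\rho)$ has a $d$-solution in which each monochromatic component of $G-R$ has treewidth at most $w$.
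\end{lem}

\begin{proof}
Let $w$ be given by Lemma~\ref{Flowers} for
\[
t:=k_1,\qquad m:=2^{a+1}(f+h),\qquad p:=a+1+6\cdot2^a(f^2+2a+1).
\]
Suppose that $\II=(G,\EE,R,\rho)$ is a counterexample with $|V(G)\setminus R|$ minimum. Enlarging $\EE$ only makes (S3) more restrictive. So we may assume that no set can be added to $\EE$ without destroying admissibility.

Given a $d$-solution, call a vertex \emph{bad} if it lies in a monochromatic component of $G-R$ with treewidth greater than $w$. By Lemma~\ref{Solution}, a $d$-solution exists. Let $\phi$ be one with the fewest bad vertices, and let $Y$ be a monochromatic component of $G-R$ with treewidth greater than $w$.

Up to isomorphism, only finitely many instances have at most $|V(G)|$ vertices, and obstructions persist when gadgets are enlarged. So there exists $n_0\geq1$ such that $\mathcal{J}^{n_0}$ contains an obstruction for every inadmissible instance $\mathcal{J}$ with at most $|V(G)|$ vertices. Let $n:=n_0+a$ and $J:=\II^n$. (Although $n$ depends on $G$, the constants $d$ and $w$ do not depend on $n$.)

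The graph $J$ contains no obstruction. In particular, it is $K_t$-minor-free. Apply Lemma~\ref{Flowers} to $J$ and $Y$ to obtain a set $A$ of at most $a$ vertices, and let $A':=A\cap V(G)$.

\subsection*{Choosing the Flowers}

Let $\mathcal{A}$ be the collection of non-empty subsets of $A'$ that are rainbow under $\phi$. For $E\in\mathcal{A}$, let $J_E$ be obtained from $J$ by attaching an $n$-gadget at $E$.

\begin{claim}\label{Avoid}
There are $m$ pairwise disjoint $m$-flowers in $J$, whose union $Z$ avoids $A\cup R$, such that $J_E-Z$ contains an obstruction for every $E\in\mathcal{A}$.
\end{claim}

\begin{proof}
Let $E\in\mathcal{A}$. Then $|E|\leq h-1$, and $E\notin\EE$ by (S3). By the maximality of $\EE$ and the choice of $n$, the graph $J_E$ contains an obstruction. Apply Lemma~\ref{Skeleton} to it with $N:=A\cup R$, and let $L_E$ be the resulting linkage. Since $E\subseteq A$, each path of $L_E$ is a single vertex of $A$, or lies in the new gadget, or lies in $J-A$.

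Let $T$ consist of $R$ and the ends of the paths of the third kind, over all $E\in\mathcal{A}$. Then $|T|\leq p$. Take the flowers that Lemma~\ref{Flowers} provides for $T$. By (a), their union $Z$ avoids $A\cup R$. By (b), for each $E$ we can reroute the paths of the third kind within $J-A-Z$. So $L_E$ is equivalent to a linkage in $J_E-Z$. Lemma~\ref{Skeleton} now gives a model in $J_E-Z$ whose branch sets meet $R$ just as those of the original obstruction do. This model is an obstruction.
\end{proof}

\subsection*{Recolouring a Petal}

Consider one of these flowers, with centre $P$, and one of its petals $X$. Recall that $P\subseteq Y$, so $P$ is monochromatic and connected in $G$. Let $X':=X\cap V(G)$. Every edge of $G$ leaving $X'$ ends in $P\cup A'$.

Suppose that $E\in\EE$ meets $X'$. At least $n_0$ of the $n$ copies in the gadget at $E$ avoid $A$. These copies also avoid $P$ and have a neighbour in $X$, so they lie in $X$. It follows that $E\subseteq X'\cup P\cup A'$.

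Define an instance $\II_X=(G_X,\EE_X,R_X,\rho_X)$ as follows:
\begin{itemize}
\item $G_X$ is obtained from $G[X'\cup P\cup A']$ by contracting $P$ to a vertex $z$;
\item $\EE_X$ consists of the sets in $\EE$ that meet $X'$ and have at most one vertex in $P$, with that vertex (if any) replaced by $z$;
\item $R_X:=A'\cup\{z\}$, where $\rho_X$ agrees with $\phi$ on $A'$ and gives $z$ the colour of $P$.
\end{itemize}
Write $J/P$ for the graph obtained from $J$ by the same contraction.

\begin{claim}\label{Petal}
For some non-empty set $S\subseteq A'\cup\{z\}$ that is rainbow under $\rho_X$, there is an $(S,k_{|S|})$-model in $(J/P)[X\cup S]$.
\end{claim}

\begin{proof}
Suppose that $\II_X$ is admissible. The set $V(G_X)\setminus R_X=X'$ is a proper subset of $V(G)\setminus R$, since it avoids $P$. By the choice of $\II$, the instance $\II_X$ has a $d$-solution $\psi$ with no bad vertices. Let $\phi'$ agree with $\psi$ on $X'$ and with $\phi$ on the rest of $G$.

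By (S1) for $\psi$, no edge leaving $X'$ is monochromatic under $\phi'$. Hence $\phi'$ extends $\rho$ and satisfies (S1) and (S2). A set in $\EE$ either avoids $X'$, or has two vertices in $P$, or is coloured like its counterpart in $\EE_X$. In each case it is not rainbow. So $\phi'$ is a $d$-solution of $\II$.

Under $\phi'$, each monochromatic component of $G-R$ either lies in $X'$ and has treewidth at most $w$, or avoids $X'$ and lies in a monochromatic component under $\phi$. Thus no vertex has become bad, and the vertices of the non-empty set $X\cap Y$ are no longer bad. This contradicts the choice of $\phi$.

So $\II_X$ is inadmissible, and $\II_X^{n_0}$ contains an obstruction with respect to $R_X$ and $\rho_X$. By the above observation about gadgets, $\II_X^{n_0}$ may be regarded as a subgraph of $(J/P)[X\cup R_X]$. Since $J$ has no $\Cl{h,k}$ minor, the obstruction is of type (O2). The claim follows.
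\end{proof}

\subsection*{Assembling an Obstruction}

\begin{claim}\label{Flower}
If $Z_0$ is the vertex set of one of the flowers, then $J[Z_0\cup E]$ contains an $(E,k_{|E|})$-model for some $E\in\mathcal{A}$.
\end{claim}

\begin{proof}
Let $P$ be the centre of the flower. By the choice of $m$, some $f+h$ of its petals yield the same set $S$ in Claim~\ref{Petal}. Let $E:=S\setminus\{z\}$ and $s:=|E|$. If $z\notin S$, then the model from any one of these petals is as required.

Now assume that $z\in S$, and take the $(S,k_{s+1})$-models from $k_s+1$ of these petals. They are pairwise disjoint outside $S$. For each $v\in E$, let $M_v$ be the union of the hub sets containing $v$. Form $M$ by taking the union of the hub sets containing $z$, replacing $z$ by $P$, and adding all the body sets of the last model. Then $M$ is connected in $J$, and is adjacent to each $M_v$ through the added body sets. Every body set of the other $k_s$ models is adjacent to $M$ and to each $M_v$. Each of these $k_s$ bodies contains a model of $\Cl{h-s-1,k_s}$, because $k_{s+1}\geq k_s$. Taking $M$ as the branch set of the root gives an $(E,k_s)$-model in $J[Z_0\cup E]$.

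Finally, $E\neq\emptyset$ since $J$ has no $\Cl{h,k}$ minor. So $E\in\mathcal{A}$.
\end{proof}

There are $m$ flowers and $|\mathcal{A}|\leq2^a$, so some $f+h$ flowers yield the same set $E$ in Claim~\ref{Flower}. The resulting $(E,k_{|E|})$-models lie in $J[Z\cup E]$ and are pairwise disjoint outside $E$. By Claim~\ref{Avoid}, $J_E-Z$ contains an obstruction. By Lemma~\ref{Substitution}, so does $J=\II^n$. This contradicts the admissibility of $\II$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Structure}]
Let $h:=\tcn(\GG)$. If $h=1$, then no graph in $\GG$ has a vertex, and there is nothing to prove. Otherwise, choose $k\geq h$ with $\Cl{h,k}\notin\GG$. For each $G\in\GG$, the instance on $G$ with $\EE=\emptyset$ and $R=\emptyset$ is admissible. Lemma~\ref{Key} gives the required colouring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Colour $G\in\GG$ as in Theorem~\ref{Structure}. By Theorem~\ref{ADOV}, each monochromatic component has a 2-colouring with clustering $c$, where $c$ depends only on $\GG$. Assign each vertex the pair formed by its two colours. This colouring of $G$ has clustering $c$ and uses at most $2\tcn(\GG)-2$ colours.
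\end{proof}

\end{document}
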